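\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[text={6.5in,8.6in},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\title{Poincar\'e inequalities on groups of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We determine all connected Lie groups, relatively invariant measures and exponents $p\in[1,\infty)$ for which a global weak $L^p$-Poincar\'e inequality holds. It fails only in a rank one situation, and only from an explicit critical exponent on. In particular, it holds on every amenable connected Lie group with a right Haar measure, on every higher rank symmetric space of noncompact type, and on $\mathbb H^n$ exactly when $p<n-1$. On solvable groups with a right Haar measure the constants depend only on the derived length. We also prove the inequality on every finitely generated group of exponential growth that satisfies a law, and deduce that finitely generated groups satisfying a law have vanishing first $\ell^2$-Betti number.
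\end{abstract}
\maketitle

\section{Introduction}

Much of first-order analysis on metric measure spaces starts from a Poincar\'e inequality on balls whose constant scales like the radius; see \cite{HKST,SC}. On a Lie group such an inequality is automatic at small scales. The classical proof \cite{CSC,Kl,VSC} also works at large scales, but it loses the ratio between the volumes of the balls of radii $2r$ and $r$. It therefore says little when the volume grows exponentially.

Our aim is to decide exactly when this loss can be avoided on a connected Lie group, and to remove it on a large class of finitely generated groups.

As in \cite{MSV}, a metric measure space supports a \emph{global $L^p$-Poincar\'e inequality} if there are $C,\lambda\ge1$ such that
\begin{equation}\label{PI}
\int_B|f-f_B|^p\dd\mu\le Cr^p\int_{\lambda B}g_f^p\dd\mu
\end{equation}
for all $r>0$, all balls $B$ of radius $r$, all locally integrable $f$ and all upper gradients $g_f$ of $f$. Here $f_B$ is the mean of $f$ on $B$. On a Cayley graph we use the counting measure and $g_f(x)=|\nabla f|(x)=\max_{y\sim x}|f(y)-f(x)|$.

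Let $G$ be a connected Lie group, with the Carnot--Carath\'eodory distance $d$ of a left-invariant H\"ormander system $X=(X_1,\dots,X_k)$. We equip $G$ with the measure
\[
\mathrm d\mu=\chi\dd\rho,
\]
where $\rho$ is a right Haar measure and $\chi:G\to\mathbb R_+$ is a continuous homomorphism. These are the measures considered in \cite{BPV}, and they include the left Haar measures.

Write $\mathfrak g=\mathfrak r\oplus\mathfrak l$ for a Levi decomposition of the Lie algebra, and $\mathfrak l=\mathfrak k\oplus\mathfrak a\oplus\mathfrak n$ for an Iwasawa decomposition. The subalgebra $\mathfrak s=\mathfrak r\oplus\mathfrak a\oplus\mathfrak n$ is solvable, so its adjoint action on $\mathfrak s_{\mathbb C}$ is triangular in some basis. We call \emph{roots} the nonzero real parts of the diagonal entries. They are linear forms on $\mathfrak s$, as is
\[
\gamma(Y)=\mathrm d\chi_e(Y)+\tr\ad_{\mathfrak g/\mathfrak s}(Y)\qquad\forall Y\in\mathfrak s .
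\]
We say that $(G,\mu)$ is of \emph{hyperbolic type} if there is at least one root and, for every root $\alpha$, we have $\gamma=-q_\alpha\alpha$ with $q_\alpha>0$. In this case we set $Q=\max_\alpha q_\alpha$.

The paper rests on three arguments. The first exchanges the factors in a product of random elements, and treats solvable groups with a right Haar measure. The second is a ping-pong argument: a function of small energy that separates two large sets produces elements satisfying no short relation. The third translates a function in a direction where the measure increases, and shows that the translate is almost constant. The first and the third, transferred from a cocompact solvable subgroup, give our main result.

\begin{theorem}\label{main}
Let $G$ be a connected Lie group and $p\in[1,\infty)$. The global $L^p$-Poincar\'e inequality fails on $(G,d,\mu)$ if and only if $(G,\mu)$ is of hyperbolic type and $p\ge Q$. More precisely:
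\begin{itemize}
\item[$i)$] if $G$ is amenable and $\chi=1$, then \eqref{PI} holds;
\item[$ii)$] if $(G,\mu)$ is of hyperbolic type and $p\ge Q$, then there are a bounded smooth function $f$ and $c,C>0$ such that, for $B=B(e,r)$ and all large $r$,
\[
\int_B|f-f_B|^p\dd\mu\ge e^{cr},\qquad\int_B|Xf|^p\dd\mu\le r^C;
\]
\item[$iii)$] in all other cases \eqref{PI} holds with $\min\{r,1\}^p$ in place of $r^p$.
\end{itemize}
\end{theorem}

For example, on the $ax+b$ group with the measure $a^{-s}\,\mathrm dx\,\mathrm da/a$, the inequality fails exactly when $0<s\le p$. A symmetric space of noncompact type is a group $AN$ with a left Haar measure, and $-\gamma$ is the sum of the positive restricted roots with their multiplicities $m_\alpha$. So \eqref{PI} holds for all $p$ if the rank is at least two, and exactly for $p<m_\alpha+2m_{2\alpha}$ if the rank is one.

On $\mathbb H^n$ this range is $p<n-1$. A function that depends only on the direction outside a unit ball shows that $\lambda\ge(n-1)/(n-1-p)$ is then necessary. Thus the failure on $\mathbb H^n$ recalled in \cite{MSV} holds for every $p$ when $\lambda=1$, but not when a dilation is allowed.

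On solvable groups no structure theory is needed, and the constants do not depend on the dimension, the vector fields or the generating set.

\begin{theorem}\label{solvable}
Let $G$ be a solvable group of derived length $\ell$, which is either a connected Lie group or finitely generated. For every $p\in[1,\infty)$ and every ball $B$ of radius $r$,
\[
\|f-f_B\|_{L^p(B,\rho)}\le10^\ell\,r\,\|g_f\|_{L^p(5^\ell B,\rho)}.
\]
\end{theorem}

A group satisfies a \emph{law} if some nontrivial reduced word is equal to $e$ for all values of its variables in the group. Solvable groups and groups of bounded exponent are examples.

\begin{theorem}\label{law}
A finitely generated group of exponential growth that satisfies a law supports a global $L^p$-Poincar\'e inequality for every $p\in[1,\infty)$. If the group is nonamenable, the factor $r^p$ can be omitted.
\end{theorem}

\begin{corollary}\label{cor}
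Let $G$ be a finitely generated group satisfying a law.
\begin{itemize}
\item[$i)$] If $G$ is nonamenable, $p\in[1,\infty)$ and $|\nabla f|\in\ell^p(G)$, then $f-c\in\ell^p(G)$ for some constant $c$.
\item[$ii)$] The first $\ell^2$-Betti number of $G$ is zero.
\item[$iii)$] If $G$ has exponential growth, there are $c,C>0$ with the following property. Whenever two components of $G\setminus Z$ each contain a ball of radius $r\ge1$, some ball of radius $Cr$ contains at least $ce^{cr}$ points of $Z$.
\end{itemize}
\end{corollary}

Bruno, Peloso and Vallarino \cite{BPV} proved a Poincar\'e inequality on every $(G,d,\mu)$, with a constant that grows exponentially with the radius. Global inequalities in exponential growth were obtained for flow measures on trees in \cite{LSTV}. Mc Court, Santagati and Vallarino \cite{MSV} then proved them on hyperbolic-type spaces $N\times\mathbb R_+$, which include the rank one extensions of stratified groups with a right Haar measure. That paper is our starting point. It is not contained in ours: it allows bases $N$ that are not groups, and it enlarges large balls by an additive constant only. Hume, Mackay and Tessera \cite{HMT} studied Poincar\'e inequalities on Lie groups for optimally chosen subsets instead of balls, and found a related dichotomy between rank one and higher rank.

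For Heintze groups with a left Haar measure, $Q$ is the critical exponent of the first $L^p$-cohomology, computed by Pansu \cite{P}; see also Cornulier and Tessera \cite{CT}. Section \ref{sec:model} makes quantitative some ideas from these works, namely the Mautner phenomenon and the passage to normalisers. Vanishing of the cohomology does not suffice for \eqref{PI}, as Theorem \ref{main} shows for $\mathbb H^2\times\mathbb R$. The reduction to solvable groups is standard, see \cite{C}, and the transference step follows \cite{CSC2,MSV}.

The closest results to Theorem \ref{law} and Corollary \ref{cor} that we know are the following. Dru\c tu and Sapir \cite{DS} used a ping-pong argument to show that a law excludes cut points in asymptotic cones, unless the group is virtually cyclic. Feldkamp and Kionke \cite{FK} proved $ii)$ for Burnside groups of large prime exponent. Property $iii)$ excludes coarse separation by sets of subexponential growth, which Bensaid, Genevois and Tessera established for particular families of solvable groups; see \cite[Prop.~7.7]{BGT}. We do not obtain \eqref{PI} for groups of intermediate growth satisfying a law; for those we prove only the weaker estimate \eqref{weak}.

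Section \ref{sec:law} contains the proofs of Theorems \ref{solvable} and \ref{law} and of Corollary \ref{cor}. In Section \ref{sec:model} we construct and analyse a solvable model of a connected Lie group. In Section \ref{sec:transf} we return to the original group and prove Theorem \ref{main}.

\medskip
Functions are real-valued and $p\in[1,\infty)$ is fixed. The letters $c,C$ stand for positive constants that may vary, independent of functions and radii, except where $c$ is a constant subtracted from a function.

\section{Poincar\'e inequalities on groups satisfying a law}\label{sec:law}

\subsection{Setting and preliminary notions}
We work in two settings.
\begin{itemize}
\item[(L)] $G$ is a connected Lie group with a Carnot--Carath\'eodory distance, $f$ is locally integrable and $g_f$ is an upper gradient.
\item[(W)] $G$ is a second countable locally compact group, with the word distance of a compact symmetric generating neighbourhood $U$ of $e$. Radii are at least $1$, $f$ is continuous and $g_f(x)=|\nabla f|(x)=\max_{h\in U}|f(xh)-f(x)|$.
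\end{itemize}
Cayley graphs belong to (W). Put $|h|=d(e,h)$, let $B_r$ be the closed ball of radius $r$ about $e$, and let $\omega$ be a left Haar measure. With $\mu=\chi\rho$ as before, write
\[
\|u\|_r=\|u\|_{L^p(B_r,\mu)},\qquad T_hu(x)=u(xh),
\]
so that $T_hT_{h'}=T_{hh'}$. Left translations are isometries and multiply $\mu$ by constants, so it is enough to consider the balls $B_r$. Recall also that $\|f-f_{B_r}\|_r\le2\inf_c\|f-c\|_r$.

\begin{lemma}
Let $b\ge0$ be the Lipschitz constant of $\log\chi$. Then
\begin{gather}
\|T_hu\|_r\le\chi(h)^{-1/p}\|u\|_{r+|h|},\label{shift}\\
\|T_hf-f\|_r\le|h|e^{b|h|}\|g_f\|_{r+|h|},\label{pseudo}\\
\inf_c\|f-c\|_r^p\le\frac{\omega(B_{2r})}{\omega(B_r)}\sup_{|h|\le2r}\|T_hf-f\|_r^p.\label{crude}
\end{gather}
\end{lemma}

\begin{proof}
Inequality \eqref{shift} is a change of variables. For \eqref{pseudo}, bound $|f(xh)-f(x)|$ by the integral, or sum, of $g_f$ along the left translate by $x$ of a geodesic from $e$ to $h$. Then use Minkowski's inequality and \eqref{shift}. For \eqref{crude}, average $\|f-f(y)\|_r^p$ over $y\in B_r$ with respect to $\omega$, and substitute $y=xh$.
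\end{proof}

In setting (L) the measure $\omega$ is locally doubling \cite{VSC}. Hence \eqref{pseudo} and \eqref{crude} give \eqref{PI}, with $\lambda=3$, on each bounded range of radii. We call this the local Poincar\'e inequality.

For the rest of this section $\chi=1$, so that $\mu=\rho$ and $b=0$.

\subsection{Solvable groups}
The induction on the derived length requires a statement about random points that may be dependent.

\begin{lemma}\label{swap}
Let $N$ be a closed subgroup of $G$ of derived length at most $\ell$. Let $u,v$ be random points of $B_R$, each with distribution at most $M\rho$, such that $uN=vN$ almost surely. Then
\[
\bigl(\mathbb E|f(u)-f(v)|^p\bigr)^{1/p}\le C_\ell\,R\,M^{1/p}\|g_f\|_{5^\ell R},\qquad C_\ell=\tfrac89(10^\ell-1).
\]
\end{lemma}

\begin{proof}
For $\ell=0$ we have $u=v$. Let $\ell\ge1$. Fix a right Haar measure $\rho_N$ on $N$, and let $\theta$ be its normalised restriction to $N\cap B_{2R}$.

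We first make an observation. Suppose that a random pair $(x,h)\in B_{3R}\times N$ has distribution at most $M\rho\otimes\theta$. Then $xh\in B_{5R}$ has distribution at most $M\rho$, by right invariance, and \eqref{pseudo} gives
\begin{equation}\label{step}
\bigl(\mathbb E|f(xh)-f(x)|^p\bigr)^{1/p}\le2R\,M^{1/p}\|g_f\|_{5R}.
\end{equation}

Let $Y$ be the image of the compact set $B_R$ in $G/N$, and choose a Borel section $\sigma:Y\to B_R$. The map $(y,n)\mapsto\sigma(y)n$ identifies $Y\times N$ with $B_RN$. For each Borel set $Y'\subset Y$, the measure $A\mapsto\rho(\sigma(Y')A)$ on $N$ is right-invariant and locally finite, so it is a multiple of $\rho_N$. In these coordinates, therefore, $\rho=\tau\otimes\rho_N$ for some measure $\tau$ on $Y$.

Put $y=uN$ and $s=\sigma(y)$, and write $u=sn$, so that $n\in N\cap B_{2R}$. Let $m$ have distribution $\theta$ and be independent of $(u,v)$. The distribution of $(y,n,m)$ is at most
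\[
M\,\rho_N(N\cap B_{2R})\;\tau\otimes\theta\otimes\theta .
\]
This bound is symmetric in $n$ and $m$. Hence both $(sn,m)$ and $(sm,n)$ have distribution at most $M\rho\otimes\theta$.

Consider the chain
\[
u=sn,\qquad snm,\qquad smn,\qquad sm .
\]
Its first and last steps satisfy \eqref{step}. The two middle points lie in $B_{5R}$, have distribution at most $M\rho$, and belong to the same coset of $\overline{[N,N]}$. This subgroup has derived length at most $\ell-1$, so by induction
\[
\bigl(\mathbb E|f(u)-f(sm)|^p\bigr)^{1/p}\le(4+5C_{\ell-1})R\,M^{1/p}\|g_f\|_{5^\ell R}.
\]
Since $vN=y$, the same estimate holds for $v$, with the same point $sm$. It remains to note that $C_\ell=8+10C_{\ell-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{solvable}]
Take $N=G$, $R=r$ and $M=1/\rho(B_r)$, with $u,v$ independent and $\rho$-uniform on $B_r$. By Jensen's inequality, $M\|f-f_{B_r}\|_r^p\le\mathbb E|f(u)-f(v)|^p$, and Lemma \ref{swap} applies.
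\end{proof}

This proof is valid for every solvable group in setting (W), a fact we shall use in Section \ref{sec:transf}.

\subsection{Arbitrary laws}
Let $G$ be a finitely generated group satisfying a law. Substituting a product of two new variables for each variable, we obtain a law $w$ in which \emph{consecutive letters involve different variables}. Let $n\ge2$ be its length.

\begin{proposition}\label{pingpong}
Let $A_0,A_1\subset B_R$, and let $\phi:G\to\mathbb R$ be equal to $0$ on $A_0$ and to $1$ on $A_1$. Then
\[
\min\{\#A_0,\#A_1\}\le16n^2K^2,\qquad\text{where }K=(4n^2R)^p\|\nabla\phi\|_{4nR}^p .
\]
\end{proposition}

\begin{proof}
Suppose not. Put $\varepsilon=1/(2n)$ and, for $h\in B_{2nR}$,
\[
\Sigma(h)=\{z\in B_{2nR}:|\phi(zh)-\phi(z)|>\varepsilon\}.
\]
By \eqref{pseudo} and Chebyshev's inequality, $\#\Sigma(h)\le K$. For $(a,b)\in A_0\times A_1$ we have $a\in\Sigma(a^{-1}b)$, so $K\ge1$. Define
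\begin{align*}
\Sigma_1(a,b)&=\Sigma(a^{-1})\cup\Sigma(b^{-1})\cup\Sigma(a^{-1}b)\cup\Sigma(b^{-1}a),\\
\Sigma_2(a,b)&=\Sigma_1(a,b)\cup\bigcup_{z\in\Sigma_1(a,b)}\Sigma(z^{-1}).
\end{align*}
Both sets are symmetric in $a,b$, and $\#\Sigma_2(a,b)\le8K^2$.

For each variable $x$ of $w$, choose $(a_x,b_x)\in A_0\times A_1$ uniformly and independently. There are at most $n$ variables, so by a union bound some choice satisfies
\begin{equation}\label{generic}
a_x,b_x\notin\Sigma_2(a_y,b_y)\qquad\text{for all variables }x\ne y .
\end{equation}
We show that $w\ne e$ under the substitution $x=a_x^{-1}b_x$.

The $j$-th letter of $w$ becomes $\alpha_j^{-1}\beta_j$, where $(\alpha_j,\beta_j)$ is $(a_x,b_x)$ for a letter $x$ and $(b_x,a_x)$ for a letter $x^{-1}$. Define
\[
q_0=e,\qquad m_j=q_{j-1}\alpha_j^{-1},\qquad q_j=m_j\beta_j,\qquad\phi_j(v)=\phi(m_j^{-1}v).
\]
Any two of the points $q_0,m_1,q_1,\dots,m_n,q_n$ are at distance at most $2nR$, and
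\begin{equation}\label{jump}
|\phi_j(q_j)-\phi_j(q_{j-1})|=|\phi(\beta_j)-\phi(\alpha_j)|=1 .
\end{equation}
We claim that $\phi_i$ is almost constant along every letter other than the $i$-th:
\begin{equation}\label{claim}
\begin{aligned}
|\phi_i(v)-\phi_i(q_{j-1})|&\le\varepsilon&&\text{if $j>i$ and }v\in\{m_j,q_j\},\\
|\phi_i(v)-\phi_i(q_j)|&\le\varepsilon&&\text{if $j<i$ and }v\in\{m_j,q_{j-1}\}.
\end{aligned}
\end{equation}
We prove both lines together by induction on $|i-j|$. Reversing the path exchanges the two lines and the roles of $\alpha_j$ and $\beta_j$, so it suffices to treat $j>i$.

If the first line fails, then
\[
z=m_i^{-1}q_{j-1}\in\Sigma_1(\alpha_j,\beta_j).
\]
Put $k=j-1$. If $k=i$, then $z=\beta_k$, so $\beta_k\in\Sigma_2(\alpha_j,\beta_j)$. If $k>i$, apply the induction hypothesis to $\phi_k$ along the letters $k-1,\dots,i$. It gives $|\phi_k(m_i)-\phi_k(q_{k-1})|\le n\varepsilon=1/2$. By \eqref{jump},
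\[
|\phi(\beta_kz^{-1})-\phi(\beta_k)|=|\phi_k(m_i)-\phi_k(q_k)|\ge1/2>\varepsilon .
\]
Thus $\beta_k\in\Sigma(z^{-1})$, and again $\beta_k\in\Sigma_2(\alpha_j,\beta_j)$. The letters $k$ and $j$ are consecutive, so they involve different variables. This contradicts \eqref{generic} and proves \eqref{claim}.

Taking $i=1$ in \eqref{claim}, we get $|\phi_1(q_n)-\phi_1(q_1)|\le1/2$. By \eqref{jump} it follows that $q_n\ne q_0=e$. But $q_n$ is a value of the law $w$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{law}]
Let $c$ be a median of $f$ on $B_R$ and put $\mathcal E=\|\nabla f\|_{4nR}$. We may assume $\mathcal E>0$. For $t>0$, apply Proposition \ref{pingpong} to $\min\{1,(f-c)_+/t\}$ and to $\min\{1,(c-f)_+/t\}$. Each of these functions vanishes on at least half of $B_R$, so
\begin{equation}\label{weak}
\#\{x\in B_R:|f(x)-c|\ge t\}\le C_0\,(R\,\mathcal E/t)^{2p},
\end{equation}
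where $C_0$ depends only on $n$ and $p$. No growth assumption has been used so far.

Let $V(r)=\#B_r$. By exponential growth, there is an integer $\kappa\ge2$ such that $V((\kappa-1)r)\ge2C_0V(r)^2$ for all integers $r\ge1$. Take $R=\kappa r$ and $t=R\,\mathcal E\,V(r)^{-1/p}$. The set in \eqref{weak} then has at most $V(R-r)/2$ points. Hence, for each $x\in B_r$, at least half of the elements $h\in B_{R-r}$ satisfy $|f(xh)-c|<t$, and so
\[
(|f(x)-c|-t)_+^p\le\frac2{V(R-r)}\sum_{h\in B_{R-r}}|f(xh)-f(x)|^p .
\]
Summing over $x\in B_r$ and using \eqref{pseudo}, we obtain
\begin{equation}\label{lawPI}
\|f-c\|_r\le tV(r)^{1/p}+2R\,\mathcal E=3\kappa r\,\|\nabla f\|_{4n\kappa r}.
\end{equation}
This is the global Poincar\'e inequality.

Now let $G$ be nonamenable, so that $\|u\|_{\ell^p}\le A\|\nabla u\|_{\ell^p}$ for some $A$ and all finitely supported $u$. Fix $\delta>0$ with $A(e^\delta-1)\le1/2$. Let $c=f_{B_{2r+1}}$ and
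\[
u(x)=(f(x)-c)\,e^{-\delta(|x|-r)_+}\mathbf 1_{B_{2r}}(x).
\]
Then
\[
|\nabla u|\le(e^\delta-1)|u|+\bigl(|\nabla f|+e^{-\delta r}|f-c|\bigr)\mathbf 1_{B_{2r+1}} .
\]
The first term can be absorbed, which gives
\[
\|f-c\|_r\le\|u\|_{\ell^p}\le2A\|\nabla f\|_{2r+1}+2Ae^{-\delta r}\|f-c\|_{2r+1}.
\]
Since $re^{-\delta r}$ is bounded, \eqref{lawPI} shows that the right-hand side is at most $C\|\nabla f\|_{Cr}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A nonamenable group has exponential growth. So in case $i)$ Theorem \ref{law} gives $\|f-f_{B_r}\|_r\le C\|\nabla f\|_{\ell^p}$ for all $r$. In particular the numbers $f_{B_r}$ are bounded, and by Fatou's lemma any limit point $c$ satisfies $f-c\in\ell^p(G)$.

For $p=2$, statement $i)$ says that $H^1(G,\ell^2(G))=0$. For nonamenable groups this is equivalent to the vanishing of the first $\ell^2$-Betti number \cite{BV}. For amenable groups that number is always zero \cite{CG}. This proves $ii)$.

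For $iii)$, let $A$ be one of the two components, and join the centres of the two balls by a path. Along the path, the density of $A$ in the ball of radius $r$ goes from $1$ to $0$. Hence some ball of radius $r+1$ contains at least $V(r)/2$ points of $A$ and at least $V(r)/2$ points outside $A$. Apply \eqref{PI} with $p=1$ to $\mathbf 1_A$ on this ball. Since $|\nabla\mathbf 1_A|$ vanishes at distance greater than $1$ from $Z$, a concentric ball of radius $Cr$ contains at least $cV(r)/r$ points of $Z$.
\end{proof}

\section{Approximation of Lie groups by solvable groups}\label{sec:model}

\subsection{The solvable model}
Let $G$, $\chi$, $\mathfrak s$ and $\gamma$ be as in the Introduction. Let $S_0$ and $L$ be the connected subgroups with Lie algebras $\mathfrak s$ and $\mathfrak l$. Let $Z$ be the intersection of $L$ with the centre of $G$, and put $S=S_0Z$.

\begin{lemma}
The subgroup $S$ is closed, solvable and cocompact. Its identity component is $S_0$, and $Z$ is finitely generated.
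\end{lemma}

\begin{proof}
We use standard facts from \cite{Kn}. Let $\pi:G\to\bar L$ be the quotient by the radical. The Iwasawa decomposition gives a diffeomorphism $AN\times K\to\bar L$, and the centre of $\bar L$ is discrete and cocompact in $K$. The map $\pi:L\to\bar L$ is a covering, so it sends the centre of $L$ onto that of $\bar L$.

The centre of $L$ is finitely generated, and the connected linear semisimple group $\Ad_{\mathfrak g}(L)$ has finite centre. Hence $Z$ has finite index in the centre of $L$. The lemma follows, because $S_0=\pi^{-1}(AN)$ and $S=\pi^{-1}(AN\pi(Z))$.
\end{proof}

The form $\gamma$ is the differential of the homomorphism $S\to\mathbb R$ given by
\begin{equation}\label{gamma}
\gamma(s)=\log\chi(s)+\log|\det\Ad_{\mathfrak g/\mathfrak s}(s)|,
\end{equation}
for which we use the same letter. It vanishes on $Z$, since $\chi$ is trivial on $L$.

If $\mathfrak a\ne0$, the restriction of $-\gamma$ to $\mathfrak a$ is the sum of the positive restricted roots of $\mathfrak l$, which is nonzero. If $\mathfrak a=0$, that is, if $G$ is amenable, then $\gamma=\mathrm d\chi_e|_{\mathfrak r}$. Therefore
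\begin{equation}\label{zero}
\gamma=0\quad\Longleftrightarrow\quad G\text{ is amenable and }\chi=1 .
\end{equation}

In the rest of this section we place $S$ in setting (W), with the measure $\nu=e^\gamma\rho_S$, where $\rho_S$ is a right Haar measure. The symbols $|h|$, $B_r$ and $\|\cdot\|_r$ refer to $(S,\nu)$.

Given $H\in\mathfrak s$, put $a_t=\exp(tH)$. Decompose $\mathfrak s=\bigoplus_\beta\mathfrak s_\beta$ according to the real parts $\beta$ of the eigenvalues of $\ad H$, using generalised eigenspaces. Then $[\mathfrak s_\beta,\mathfrak s_{\beta'}]\subset\mathfrak s_{\beta+\beta'}$. For $\beta\ne0$ the map $\ad H$ is invertible on $\mathfrak s_\beta$, so $\mathfrak s_\beta$ lies in the nilpotent ideal $\mathfrak m=[\mathfrak s,\mathfrak s]$, on which $\gamma$ vanishes.

\subsection{Poincar\'e inequalities}
In this subsection we assume that $\gamma\ne0$, and that $p<Q$ if $(G,\mu)$ is of hyperbolic type. We choose $H$ with $\gamma(H)>0$. If there are roots, we also require that some root $\alpha$ satisfies
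\begin{equation}\label{choice}
\alpha(H)\ne0,\qquad\alpha(H)>-\gamma(H)/p .
\end{equation}
This is possible. If some root $\alpha$ is not a negative multiple of $\gamma$, both forms can be made positive at $H$. Otherwise take the root with $\gamma=-Q\alpha$.

For a continuous function $F$ on $S$ and an integer $R\ge1$, put $F_R=T_{a_R}F$. Then $F_R-F=\sum_{j=0}^{R-1}T_{a_j}(T_{a_1}F-F)$. By \eqref{shift} and \eqref{pseudo}, the norms of the terms are dominated by a geometric series, so
\begin{equation}\label{close}
\|F_R-F\|_{2R}\le C\|\nabla F\|_{CR}.
\end{equation}
We shall prove that $F_R$ is exponentially close to a constant on a ball of radius comparable to $R$.

\begin{definition}
A relatively compact set $\Omega\subset S$ is \emph{negligible} if there are $c,C>0$ such that
\[
\|T_hF_R-F_R\|_{cR}\le Ce^{-cR}\|\nabla F\|_{CR}
\]
for all $h\in\Omega$, all continuous $F$ and all integers $R\ge C$. We denote by $\mathfrak h$ the set of $Y\in\mathfrak s$ for which $\exp([-1,1]Y)$ is negligible.
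\end{definition}

Finite unions and products of negligible sets are negligible, by \eqref{shift} and the identity $T_{hh'}-I=T_h(T_{h'}-I)+(T_h-I)$. Choose $Y_1,\dots,Y_k\in\mathfrak h$ generating the same Lie algebra as $\mathfrak h$. The compact set $\bigcup_i\exp([-1,1]Y_i)$ generates the corresponding connected Lie group. By Baire's theorem, every compact subset of that group, in its Lie topology, lies in a power of this set. It follows that $\mathfrak h$ is a subalgebra and that all these compact subsets are negligible.

\begin{lemma}\label{mautner}
If $\beta>-\gamma(H)/p$, then $\mathfrak s_\beta\subset\mathfrak h$. Moreover, finite subsets of $Z$ are negligible.
\end{lemma}

\begin{proof}
Let $Y\in\mathfrak s_\beta$ and $h=\exp(tY)$ with $|t|\le1$. The norm of $\Ad(a_{-R})Y$ is at most $CR^Ce^{-\beta R}$. So there is a positive integer $n\le C(1+R^Ce^{-\beta R})$ such that
\[
k=\exp\bigl(t\Ad(a_{-R})Y/n\bigr)\in U .
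\]
Since $ha_R=a_Rk^n$,
\[
T_hF_R-F_R=\sum_{j=0}^{n-1}T_{a_Rk^j}(T_kF-F).
\]
The element $a_Rk^j=\exp(tjY/n)a_R$ has length at most $CR$, and $\gamma(a_Rk^j)\ge R\gamma(H)-C$. By \eqref{shift},
\[
\|T_hF_R-F_R\|_R\le Cne^{-R\gamma(H)/p}\|\nabla F\|_{CR}\le Ce^{-cR}\|\nabla F\|_{CR}.
\]
If $h\in Z$, then $T_hF_R-F_R=T_{a_R}(T_hF-F)$, and \eqref{shift} and \eqref{pseudo} give the same bound.
\end{proof}

\begin{lemma}\label{all}
We have $\mathfrak h=\mathfrak s$.
\end{lemma}

\begin{proof}
If there are no roots, then $\mathfrak s=\mathfrak s_0$ and Lemma \ref{mautner} applies. Otherwise take $\alpha$ as in \eqref{choice} and a nonzero $Y_0\in\mathfrak s_{\alpha(H)}$. Then $Y_0\in\mathfrak h\cap\mathfrak m$. Put $z=\exp Y_0$, so that $\gamma(z)=0$. We have
\begin{equation}\label{log}
c\log j-C\le|z^j|\le C\log(2+j)\qquad\forall j\ge1 .
\end{equation}
For the upper bound, write $z^j=a_t\exp(j\Ad(a_{-t})Y_0)a_{-t}$, with $t=\pm C\log(2+j)$ chosen so that the middle factor stays bounded. For the lower bound, note that $\ad Y_0$ is nilpotent and nonzero. Thus $\Ad(z^j)$ is a nonconstant polynomial in $j$, whereas $\|\Ad(s)\|\le e^{C|s|}$ on $S$.

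We claim that every $Y\in\mathfrak s$ that normalises $\mathfrak h\cap\mathfrak m$ belongs to $\mathfrak h$. Let $h\in\exp([-1,1]Y)$ and $D=T_hF_R-F_R$, and abbreviate $\mathcal E=\|\nabla F\|_{CR}$. By \eqref{shift}, \eqref{pseudo} and \eqref{close},
\begin{equation}\label{bounded}
\|D\|_R\le C\mathcal E .
\end{equation}
Moreover,
\[
T_zD-D=T_h(T_{h^{-1}zh}F_R-F_R)-(T_zF_R-F_R).
\]
The elements $h^{-1}zh=\exp(\Ad(h^{-1})Y_0)$ are exponentials of a bounded subset of $\mathfrak h$, so they form a negligible set. Hence $\|T_zD-D\|_{c_1R}\le Ce^{-c_1R}\mathcal E$ for some $c_1\in(0,1)$.

Let $J=\lceil e^{\varepsilon R}\rceil$. By \eqref{log}, we can fix $\varepsilon\in(0,c_1/2)$ such that $|z^j|\le c_1R/2$ for $0\le j\le J$ and large $R$. Let $r=\delta R$ with $0<\delta\le c_1/2$. Telescoping and using $\gamma(z)=0$, we get
\begin{equation}\label{invariant}
\|T_{z^j}D-D\|_r\le Ce^{-c_1R/2}\mathcal E\qquad(0\le j<J).
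\end{equation}
The sets $B_rz^j$, $0\le j<J$, lie in $B_R$. If $B_rz^i$ meets $B_rz^j$, then $|z^{i-j}|\le2r$. So by \eqref{log} each point belongs to at most $Ce^{Cr}$ of these sets. Hence, by \eqref{bounded},
\[
\frac1J\sum_{j=0}^{J-1}\|T_{z^j}D\|_r^p=\frac1J\sum_{j=0}^{J-1}\int_{B_rz^j}|D|^p\dd\nu\le Ce^{(C\delta-\varepsilon)R}\mathcal E^p .
\]
Choose $\delta$ with $C\delta\le\varepsilon/2$. Applying \eqref{invariant} to the smallest term of the sum, we obtain $\|D\|_{\delta R}\le Ce^{-cR}\mathcal E$. This proves the claim.

By the claim, $\mathfrak h\cap\mathfrak m$ is its own normaliser in $\mathfrak m$. A proper subalgebra of a nilpotent Lie algebra never has this property, so $\mathfrak h\cap\mathfrak m=\mathfrak m$. Since $\mathfrak m$ is an ideal, the claim now gives $\mathfrak h=\mathfrak s$.
\end{proof}

\begin{proposition}\label{positive}
Under the assumptions of this subsection, $\inf_c\|F-c\|_r\le C\|\nabla F\|_{Cr}$ for all continuous $F$ and all $r\ge1$.
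\end{proposition}

\begin{proof}
The generating set $U$ lies in the product of a compact subset of $S_0$ and a finite subset of $Z$. So it is negligible, by Lemmas \ref{mautner} and \ref{all}. Let $R=\lceil\kappa r\rceil$ with $\kappa$ large. Writing $h\in B_{2r}$ as a product of generators and using \eqref{shift}, we get
\[
\|T_hF_R-F_R\|_r\le Ce^{Cr-cR}\|\nabla F\|_{CR},
\]
with constants independent of $\kappa$. The volume ratio in \eqref{crude} is at most $e^{Cr}$. Hence $\inf_c\|F_R-c\|_r\le C\|\nabla F\|_{CR}$ once $\kappa$ is large enough. Together with \eqref{close}, this proves the proposition.
\end{proof}

\subsection{The hyperbolic-type case}

\begin{proposition}\label{negative}
Let $(G,\mu)$ be of hyperbolic type and $p\ge Q$. There is a bounded continuous function $F$ on $S$ with the following properties.
\begin{itemize}
\item[$i)$] $\|\nabla F\|_r\le Cr^C$ for all $r\ge1$.
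\item[$ii)$] There are sets $A_0^t,A_1^t\subset B_{Ct}$, $t\ge1$, with $\nu(A_i^t)\ge ce^{Qt}$, such that for each compact $\Omega\subset S$ we have $F=i$ on $A_i^t\Omega$ for all large $t$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $H$ with $\gamma(H)=Q$. Every root then satisfies $\alpha(H)\le-1$. So $\mathfrak e=\bigoplus_{\beta\le-1}\mathfrak s_\beta$ is a nonzero nilpotent ideal, and $\mathfrak s=\mathfrak e\rtimes\mathfrak s_0$.

The universal cover of $S_0$ is a corresponding semidirect product $E\rtimes\widetilde P_0$. If $xy$ is central, with $x\in E$ and $y\in\widetilde P_0$, then $x=a_txa_{-t}\to e$ as $t\to\infty$. Thus the centre lies in $\widetilde P_0$, and $S_0=E\rtimes P_0$ for a quotient $P_0$ of $\widetilde P_0$. The same argument gives $Z\cap S_0\subset P_0$. Consequently
\[
S=E\rtimes P,\qquad P=P_0Z,\qquad\mathrm d\nu(xy)=e^{\gamma(y)}\dd x\dd y,
\]
where $\mathrm dx$ and $\mathrm dy$ are right Haar measures on $E$ and $P$. We give $P$ the word length $|\cdot|_P$ of the projection of $U$, so that $|y|_P\le|xy|$.

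Each $\mathfrak s_\beta$ is $P$-invariant. The real parts of the weights of $\mathfrak s_0$ on $\mathfrak s_\beta$ are multiples of $\gamma$ taking the value $\beta$ at $H$, so they all equal $\beta\gamma/Q$. This has two consequences.

First, $\ad\mathfrak s_0$ has purely imaginary eigenvalues on $\mathfrak s_0$. By \cite{Gu}, $P_0$ has polynomial growth and is unimodular. The same holds for $P$, which is a quotient of some $P_0\times\mathbb Z^k$.

Second, the representation $y\mapsto e^{-\beta\gamma(y)/Q}\Ad(y)|_{\mathfrak s_\beta}$ of $P$ is trivial on $Z$ and is triangular over $\mathbb C$, with diagonal entries of modulus one. Its norm therefore grows at most polynomially in $|y|_P$. Let $b=\max_U|\gamma|$. For some $m\ge0$ we obtain
\begin{equation}\label{contract}
\|\Ad(y)|_{\mathfrak e}\|\le C(1+|y|_P)^me^{-\gamma(y)/Q}\qquad\text{whenever }\gamma(y)\ge-b .
\end{equation}

Take $\phi\in C_c^\infty(E)$ equal to $1$ near $e$, and set
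\[
F(xy)=\phi(x)\min\{1,\gamma(y)_+\}.
\]
For $x'y'\in U$ we have $xyx'y'=x(yx'y^{-1})\,yy'$. So the $E$-coordinate moves by at most $C\|\Ad(y)|_{\mathfrak e}\|$ in a left-invariant Riemannian distance on $E$. Let $xy\in B_r$. By \eqref{contract}, $|\nabla F|(xy)$ vanishes unless $\gamma(y)\ge-b$ and $x$ lies within distance $Cr^m$ of $e$ in $E$. In that case
\[
|\nabla F|(xy)^p\,e^{\gamma(y)}\le Cr^{mp}e^{(1-p/Q)\gamma(y)}\le Cr^{mp}.
\]
Since $E$ and $P$ have polynomial growth, $i)$ follows.

For $i=0,1$, let $O_i$ be a nonempty open set with compact closure in the interior of $\{\phi=i\}$. Let $O$ be a compact neighbourhood of $e$ in $P$, and put $A_i^t=O_ia_tO$. Then $A_i^t\subset B_{Ct}$, and $\nu(A_i^t)$ is a constant multiple of $e^{Qt}$. Conjugation by $a_t$ contracts compact subsets of $E$ to $e$, and $\gamma(a_t)\to\infty$. This gives $ii)$.
\end{proof}

\section{Transference and main results}\label{sec:transf}

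We write $B_r^G$ for the balls of $G$ about $e$, and keep the notation $\|\cdot\|_r$ for $(S,\nu)$. Since $S$ is closed and cocompact, its inclusion in $G$ is a quasi-isometry \cite[Sect.~4.C]{CH}. Fix $D$ with $G=SB_{D-1}^G$. For a function $\Phi$ on $G$ and $s\in S$, let $M_D\Phi(s)$ be the $\mu$-mean of $\Phi$ on $sB_D^G$.

\begin{lemma}\label{compare}
For all measurable $\Phi\ge0$ on $G$, $A\subset S$ and $A'\subset G$,
\[
\int_AM_D\Phi\dd\nu\le C\int_{AB_D^G}\Phi\dd\mu,\qquad
\int_{A'}\Phi\dd\mu\le C\int_{S\cap A'B_D^G}M_D\Phi\dd\nu,
\]
where $C$ depends on $D$.
\end{lemma}

\begin{proof}
Left translation by $s$ multiplies $\mu$ by $\chi(s)|\det\Ad_{\mathfrak g}(s)|$, and $\omega=|\det\Ad_{\mathfrak s}|^{-1}\rho_S$ is a left Haar measure on $S$. By \eqref{gamma} we have $\mu(sB_D^G)\dd\omega(s)=\mu(B_D^G)\dd\nu(s)$. Fubini's theorem gives
\[
\mu(B_D^G)\int_AM_D\Phi\dd\nu=\int_G\Phi(x)\,\omega(A\cap xB_D^G)\dd\mu(x).
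\]
The set $S\cap xB_D^G$ contains a left translate of $S\cap B_1^G$ and lies in a left translate of $S\cap B_{2D}^G$. So its $\omega$-measure is bounded above and below, and both inequalities follow.
\end{proof}

\begin{proposition}\label{transfer}
Let $\eta\in\{0,1\}$. Suppose that $\inf_c\|F-c\|_r\le Cr^\eta\|\nabla F\|_{Cr}$ for all continuous $F$ on $S$ and all $r\ge1$. Then $(G,d,\mu)$ satisfies \eqref{PI} for $r\ge1$, with $r^{\eta p}$ in place of $r^p$.
\end{proposition}

\begin{proof}
Given $f$ and $g_f$ on $G$, let $F=M_Df$, which is continuous. Choose $D_1$ with $UB_D^G\subset B_{D_1}^G$. The local Poincar\'e inequality on $sB_{D_1}^G$ gives, for every constant $c$,
\[
|\nabla F|^p\le CM_{3D_1}(g_f^p),\qquad M_D(|f-c|^p)\le C|F-c|^p+CM_{3D_1}(g_f^p).
\]
Apply Lemma \ref{compare} with the radii $D$ and $3D_1$, together with the quasi-isometry. For $r\ge1$ we get
\[
\inf_c\int_{B_r^G}|f-c|^p\dd\mu\le C\inf_c\|F-c\|_{Cr}^p+C\int_{B_{Cr}^G}g_f^p\dd\mu\le Cr^{\eta p}\int_{B_{Cr}^G}g_f^p\dd\mu.\qedhere
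\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $r\le1$, statements $i)$ and $iii)$ are the local Poincar\'e inequality.

In case $i)$ we have $\nu=\rho_S$, by \eqref{zero}. Theorem \ref{solvable}, applied to $S$ in setting (W), gives the hypothesis of Proposition \ref{transfer} with $\eta=1$. In case $iii)$ we have $\gamma\ne0$, and Proposition \ref{positive} gives that hypothesis with $\eta=0$.

In case $ii)$, let $F$ be as in Proposition \ref{negative}. Choose a nonnegative $\zeta\in C_c^\infty(G)$ with $\int_S\zeta(s^{-1}x)\dd\omega(s)=1$ for all $x\in G$. To obtain one, start from a bump function that is positive on $B_D^G$ and divide it by its own integral, which is a smooth, positive, left $S$-invariant function of $x$. Set
\[
f(x)=\int_SF(s)\zeta(s^{-1}x)\dd\omega(s).
\]
Then $f$ is smooth and bounded. Since $\int_S(X_j\zeta)(s^{-1}x)\dd\omega(s)=0$, there is a compact set $\Omega\subset S$ such that
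\[
|Xf(x)|^p\le C\int_\Omega|F(sh)-F(s)|^p\dd\omega(h)\qquad\forall s\in S,\ \forall x\in sB_D^G .
\]
Lemma \ref{compare}, \eqref{pseudo} and Proposition \ref{negative} $i)$ now give
\[
\int_{B_r^G}|Xf|^p\dd\mu\le C\|\nabla F\|_{Cr}^p\le Cr^C .
\]
On the other hand, Proposition \ref{negative} $ii)$ shows that $f=i$ on $A_i^tB_D^G$ for $i=0,1$ and large $t$. These two sets lie in $B_{Ct}^G$ and, by Lemma \ref{compare}, each has $\mu$-measure at least $ce^{Qt}$. On one of them $f$ differs from its mean by at least $1/2$. Taking $t$ proportional to $r$ proves $ii)$. As $|Xf|$ is an upper gradient of $f$, inequality \eqref{PI} fails in this case for every $C$ and $\lambda$.
\end{proof}

\end{document}
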